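\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{example}[theorem]{Example}
\newenvironment{proof}{\par\noindent{\bf Proof.}}{\hfill$\square$\par\bigskip}

\newcommand{\inv}{^{-1}}
\newcommand{\G}{{\cal G}}
\newcommand{\LL}{{\cal L}}
\newcommand{\MM}{{\cal M}}
\newcommand{\OO}{{\cal O}}
\newcommand{\Ex}{{\mathbb E}}
\newcommand{\Prob}{{\mathbb P}}

\begin{document}

\title{Nested Monotilings of Groups with a Free Subgroup}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Chou and Weiss asked whether every finite subset of a group lies in a tile, that is, in a finite set some of whose left translates partition the group. Gao, Jackson and Seward raised the stronger question of whether every countable group is ccc. This means that the group is exhausted by a sequence of tiles, with each tiling refining the next one. We prove that every countable group with a non-abelian free subgroup is ccc. In particular, so are all hyperbolic and all countable acylindrically hyperbolic groups, which answers a question of MacManus and Mineh. Nothing is assumed about the position of the free subgroup. The proof combines Ramsey's theorem with a semi-random construction of independent transversals.
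\end{abstract}

\section{Introduction}

Tilings of a group by translates of one finite set were studied by Chou \cite{Chou} and Weiss \cite{Weiss}, with a view to applications in ergodic theory. We say that a product $AB$ of subsets of a group $G$ is {\em direct} if the map $(a,b)\mapsto ab$ is injective on $A\times B$, and similarly for more factors. A {\em tiling} of $G$ is a pair $(\Delta,T)$ such that $T$ is finite and $G=\Delta T$ is direct. The set $T$ is then called a {\em tile}, and $G$ is {\em monotileable} if each of its finite subsets lies in a tile. It is not known whether all groups are monotileable.

Chou proved that elementary amenable groups and residually finite groups are monotileable. Akhmedov \cite{Akh} obtained the same conclusion for hyperbolic groups, and MacManus and Mineh \cite{MM} extended it to acylindrically hyperbolic groups. In these two papers the given finite set is enlarged by a distant element, which serves to fill the gaps left by other translates. Hyperbolic geometry ensures that the translates do not collide.

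Inductive constructions in dynamics often require tilings that fit together. Following Gao, Jackson and Seward \cite{GJS}, a sequence of tilings $(\Delta_n,T_n)$ is called
\begin{itemize}
\item {\em coherent} if each $xT_{n+1}$, with $x\in\Delta_{n+1}$, is a union of sets $yT_n$, with $y\in\Delta_n$,
\item {\em centered} if $1\in\Delta_n$ for all $n$, and
\item {\em cofinal} if the sets $T_n$ increase and their union is $G$.
\end{itemize}
A countable group is {\em ccc} if it has a sequence of tilings with these three properties. In \cite[Chapter~4]{GJS} this is established for countable groups that are nilpotent, polycyclic, locally finite or residually finite, and for non-trivial free products. Whether every countable group is ccc is an open problem (see \cite{GJS,MM,Seward}). Seward \cite{Seward} studied a weaker property in which several shapes are allowed at each level. For amenable groups, the version with F\o lner tiles is treated in \cite{CC,DFGS}, and group extensions are considered in \cite{CMR}. MacManus and Mineh asked whether hyperbolic groups, or acylindrically hyperbolic groups, are ccc \cite[Question~6.4]{MM}.

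In this paper we prove that every countable group $G$ with a non-abelian free subgroup is ccc (Theorem~\ref{main}). This settles the problem for all such groups; it remains open for groups without free subgroups. More precisely, we construct finite sets $A_1,A_2,\dots$ containing $1$ such that every element of $G$ has a unique expression $\cdots a_3a_2a_1$, where $a_n\in A_n$ and almost all the $a_n$ are trivial.

We retain from \cite{Akh,MM} the idea of filling gaps by means of distant pieces of the tile. For nested tilings these pieces have to be whole copies of the preceding tile, and so they have to be kept far apart. If we use $d$ pieces, placed along free generators, then there are $d$ ways to fill a gap. However, each of them may collide with $Cd$ ways of filling other gaps, for a large constant $C$. This is out of the range of a direct use of the local lemma. We show that, whatever the ambient group is, the graph of collisions has few triangles. This allows us to use the method of Johansson \cite{Joh} for colouring triangle-free graphs.

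The paper is organized as follows. In Section~\ref{SecPatch} we introduce patch systems, which record the freedom that one has in tiling with a given set. Section~\ref{SecTrans} contains the result on graphs, and in Section~\ref{SecOptions} we apply it to groups with a free subgroup. In Section~\ref{SecClass} we show that a tile with a patch system can always be enlarged to another such tile, and we deduce the main theorem. Some examples are collected in Section~\ref{SecEx}.

\section{Patch systems}\label{SecPatch}

In this section we formulate the induction hypothesis and prove three elementary lemmas. Let $G$ be a countable group. We fix a left invariant metric on $G$ with finite balls. A {\em $C$-path} is a finite sequence in which consecutive terms are at distance at most $C$. Given $K\subseteq G$, a set $Z$ is {\em $K$-separated} if $z\inv z'\notin K$ for all distinct $z,z'\in Z$.

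A {\em hull} is an inclusion preserving map $h$, from the set of finite subsets of $G$ to itself, for which there is a constant $C$ such that, for every finite $X$,
\begin{itemize}
\item $X\subseteq h(X)$ and $|h(X)|\le C|X|$, and
\item every point of $h(X)$ is joined to a point of $X$ by a $C$-path in $h(X)$.
\end{itemize}
For example, $X\mapsto XN$ is a hull if $N$ is finite and $1\in N$. A composition of hulls is a hull. We do not require hulls to commute with translations.

Let $T$ be a finite set with $1\in T$. A {\em patch system} for $T$ consists of a hull $h$ and a family $\G$ of pairs $(P,S)$ of finite sets, with $P\subseteq S$ and $PT$ direct, that satisfy the following conditions.
\begin{itemize}
\item[(P1)] $(\emptyset,\emptyset)\in\G$, and $(gP,gS)\in\G$ for all $(P,S)\in\G$ and $g\in G$.
\item[(P2)] If $(P_1,S_1),(P_2,S_2)\in\G$ and $S_1\cap S_2=\emptyset$, then $(P_1\cup P_2,S_1\cup S_2)\in\G$.
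\item[(P3)] If $(P,S)\in\G$ and $U$ is finite, then there is $(P',S')\in\G$ with $P\subseteq P'$, $U\subseteq P'T$ and $S'\subseteq h(S\cup U)$.
\end{itemize}
The members of $\G$ are called {\em patches}, and $S$ is the {\em support} of $(P,S)$. The set $T=\{1\}$ has a patch system, given by all pairs of finite sets $P\subseteq S$ and the identity hull. Since $1\in T$, we have
\begin{equation}\label{dead}
PT\setminus P\subseteq P'T\setminus P'\quad\text{whenever $P\subseteq P'$ and $P'T$ is direct.}
\end{equation}

\begin{lemma}\label{absorb}
Let $h$ be a hull and let $B$ be a finite set containing $1$. There is a finite set $K=K\inv\supseteq BB\inv$ such that every $K$-separated set $Z$ admits a hull $h_Z$ with the following property. For each finite $X$ there is a finite $Z_X\subseteq Z$ such that
$$h_Z(X)=h(X\cup Z_XB)\quad\text{and}\quad zB\cap h_Z(X)=\emptyset\ \text{ for all } z\in Z\setminus Z_X.$$
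\end{lemma}

\begin{proof}
Let $C$ be a positive integer that serves as the constant of $h$ and bounds the distance from $1$ to the elements of $B$. Put $\rho=2C^2|B|$ and let $K$ be the closed ball of radius $2\rho$ about $1$. Given $Z$ and $X$, define increasing sequences by
$$Z_0=\emptyset,\qquad X_i=h(X\cup Z_iB),\qquad Z_{i+1}=\{z\in Z\mid zB\cap X_i\ne\emptyset\}.$$
By induction, every point of $X_i$ is joined to $X$ by a $C$-path in $X_i$.

The balls of radius $\rho$ about the points of $Z$ are disjoint, so at most $|X|$ of them meet $X$. If $z\in Z_{i+1}$ and its ball misses $X$, then some $C$-path in $X_i$ starts within distance $C$ of $z$ and leaves this ball. Hence the ball contains at least $\rho/C$ points of $X_i$. Therefore
$$|Z_{i+1}|\le |X|+\frac{C^2}{\rho}\bigl(|X|+|B||Z_i|\bigr)\le\frac32|X|+\frac12|Z_i|,$$
and so $|Z_i|\le3|X|$ for all $i$. Thus both sequences stabilize. We let $Z_X$ and $h_Z(X)$ be their final values. They are monotone in $X$, and $|h_Z(X)|\le C(1+3|B|)|X|$.
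\end{proof}

\begin{lemma}\label{bootstrap}
Let $N$ be a finite set. Suppose that three subsets of $yN$ are attached to each $y\in G$, and that all these sets are pairwise disjoint. Then there is a hull $h_0$ such that, for every finite $X$ and every $y\notin h_0(X)$, at most one of the sets attached to $y$ meets $h_0(X)$.
\end{lemma}

\begin{proof}
Start with $Y=X$, and repeatedly add to $Y$ a point $y\notin Y$ two of whose sets meet $Y$. Consider the number of sets that meet $Y$ and are attached to points outside $Y$. Initially it is at most $|X|$. Each step lowers it, because at least two sets cease to be counted and $y$ belongs to at most one set. So the process stops after at most $|X|$ steps. Its result $h_0(X)$ is the least superset of $X$ with the stated property, and hence it is monotone in $X$. Each added point is at bounded distance from an earlier one.
\end{proof}

\begin{lemma}\label{cover}
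Let $D$ be a finite set. Suppose that two sets are attached to each $y\in D$, and that all these sets are pairwise disjoint. Then $D$ is covered by pairwise disjoint sets of the form $\{y\}\cup F$, where $y\in D$ and $F$ is attached to $y$.
\end{lemma}

\begin{proof}
We use induction on $|D|$. If $D\ne\emptyset$, then one of the $2|D|$ sets misses $D$. Call it $F$, and let it be attached to $y$. Cover $D\setminus\{y\}$ by induction. If $y$ is not yet covered, add $\{y\}\cup F$.
\end{proof}

\section{Independent transversals}\label{SecTrans}

In this section we select one vertex from each of many sets in a graph, so that no two selected vertices are adjacent. The weighted rounds in the proof follow Johansson \cite{Joh} (see also \cite[Chapter~13]{MR}), and the removal of triangles by sampling follows \cite{AKS}. Related existence theorems, with much better constants, appear in \cite{AA,ABD}. We give a full proof because we also need the selection to leave many vertices available.

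We use the Lov\'asz local lemma \cite[Lemma~5.1.1]{AS} in the following form. Consider countably many events, each determined by finitely many members of a family of independent random variables with finite ranges. Suppose that there are numbers $0\le x_A<1$ with $\Prob(A)\le x_A\prod_B(1-x_B)$ for every event $A$, where $B$ runs over the other events sharing a variable with $A$. Then some outcome avoids all the events. (The countable case follows from the finite one by compactness.)

In the presence of a large parameter $d$, we call a family of events {\em negligible} if each has probability at most $\exp(-d^{c})$, for a constant $c>0$, each involves $d^{O(1)}$ variables, and each variable is involved in $d^{O(1)}$ of them. By the local lemma, a negligible family can be avoided if $d$ is large. The following estimate is well known (compare \cite{GLSS}).

\begin{lemma}\label{tail}
Let $Y$ be a finite sum of $[0,1]$-valued functions of independent random variables, where each variable occurs in at most $k$ summands. If $\mu=\Ex Y$ and $s>0$, then
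$$\Prob(|Y-\mu|\ge s)\le2\exp\left(-\frac{s^2}{2k(\mu+s)}\right).$$
\end{lemma}

\begin{proof}
Let $Y_i$ be the summands and let $\lambda$ be real. Finner's generalization of H\"older's inequality \cite{Finner} and convexity give
$$\Ex e^{\lambda Y}\le\prod_i\bigl(\Ex e^{k\lambda Y_i}\bigr)^{1/k}\le\exp\bigl(\mu(e^{k\lambda}-1)/k\bigr).$$
So $Y/k$ satisfies the Chernoff bounds of a Poisson variable with mean $\mu/k$.
\end{proof}

\begin{theorem}\label{transversal}
For every $C\ge1$ there are $\delta>0$ and $d_0$ such that the following holds for $d\ge d_0$. Let $\Gamma$ be a countable graph, and let each of $\LL$ and $\MM$ be a family of pairwise disjoint sets of vertices. Assume that
\begin{itemize}
\item[(i)] every vertex has at most $Cd$ neighbours,
\item[(ii)] if $L\in\LL\cup\MM$, then $d/C\le|L|\le Cd$ and every vertex has at most $C$ neighbours in $L$,
\item[(iii)] one vertex of each triangle can be designated as its apex, so that every vertex lies in at most $Cd$ triangles of which it is not the apex.
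\end{itemize}
Then there is an independent set $I$, consisting of one vertex from each member of $\LL$, such that every member of $\MM$ has at least $\delta d$ vertices with no neighbour in $I$.
\end{theorem}

\begin{proof}
All constants depend only on $C$, and $d$ is assumed to be large. We call the members of $\LL$ {\em lists}, and we write $\Gamma(v)$ for the set of neighbours of $v$.

\medskip\noindent{\it Step 1: removing the triangles.}
Put $q=1/(2\sqrt{Cd})$ and $n=qd$, so that $n$ has order $\sqrt d$. Mark the vertices independently with probability $q$. A vertex is {\em retained} if it is marked and it is the apex of every triangle of marked vertices that contains it. The retained vertices span no triangle. By (iii), each vertex is retained with probability between $3q/4$ and $q$. We claim that, for some outcome,
\begin{itemize}
\item[(a)] every vertex of $\Gamma$ has at most $2Cn$ marked neighbours,
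\item[(b)] every list has between $n/(2C)$ and $2Cn$ retained vertices,
\item[(c)] any two lists, possibly equal, are joined by at most $\sqrt n$ edges with marked ends.
\end{itemize}
Indeed, by (ii), Lemma~\ref{tail} applies to these three counts with $k=C+1$. Their means are, respectively, at most $Cn$, between $3n/(4C)$ and $Cn$, and at most $C^2dq^2=C/4$. In (c) we only need to consider lists joined by an edge. So the failures form a negligible family. We fix an outcome satisfying (a)--(c).

\medskip\noindent{\it Step 2: one round.}
A {\em state} with positive parameters $(\beta,E,\gamma,\Lambda)$ consists of the following data.
\begin{itemize}
\item An independent set $I_0$, formed by one vertex from each of some lists. These lists are {\em closed} and the others are {\em open}.
\item A weight function $w$ with values in $[0,\beta/n]$, supported on the retained vertices of open lists that have no neighbour in $I_0$. Every open list $L$ satisfies
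$$w(L)=1\quad\text{and}\quad\sum_{v\in L}w(v)\,w(\Gamma(v))\le E.$$
\item For each $M\in\MM$, a set $M_0\subseteq M$ of vertices with no neighbour in $I_0$, such that
$$|M_0|\ge\gamma d\quad\text{and}\quad\sum_{v\in M_0}w(\Gamma(v))\le\Lambda|M_0|.$$
\end{itemize}
By (a), we can always take $\Lambda=2C\beta$. A state is {\em flat} if $w(\Gamma(u))\le1/10$ whenever $w(u)>0$. We start with $I_0=\emptyset$, $M_0=M$ and uniform weights on the retained vertices of each list. Here $\beta=2C$, $\gamma=1/C$ and $E=E_0:=4C^2$. Put $\eta=1/(4E_0)$ and $\varepsilon=\eta/100$.

We claim that a state with constant parameters and $E\le E_0$ yields another state with constant parameters, in which $E$ is replaced by $(1-\eta/4)E$. Moreover, if the first state is flat, then $\Lambda$ can be replaced by $(1-\eta/4)\Lambda$.

Activate the vertices independently, $v$ with probability $\eta w(v)$. Let $\xi_v$ be the indicator of the event that no neighbour of $v$ is activated. By (a),
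\begin{equation}\label{kappa}
\kappa_v:=\Ex\xi_v=(1+O(1/n))\exp\bigl(-\eta w(\Gamma(v))\bigr),
\end{equation}
and this is bounded below by a positive constant. If an open list has an activated vertex $v$ with $\xi_v=1$, we close it and add one such vertex to $I_0$. The set $I_0$ remains independent. For $u$ in an open list, let $\omega_u$ be the indicator that this list stays open. Put
$$w'(u)=w(u)\xi_u\omega_u/\kappa_u,\qquad M_0'=\{v\in M_0\mid\xi_v=1\}.$$

A list stays open only if none of its vertices is activated, or one of them is activated together with a neighbour. Conditioning on $\xi_u=\xi_v=1$ prevents the activation of at most $2C$ vertices of each list. Hence, for every open list $L$ and all vertices $u,v$,
\begin{equation}\label{open}
\Prob(L\text{ stays open}\mid\xi_u=\xi_v=1)\le e^{-\eta(1-2C\beta/n)}+\eta^2E_0\le1-\eta/2.
\end{equation}

We ask for the following inequalities, for each open list $L$ and each $M\in\MM$. Here $u$ ranges over the vertices of positive weight, and (\ref{load}) is required only if the state is flat.
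\begin{gather}
\sum_{v\in L}\frac{w(v)\xi_v}{\kappa_v}\ge1-\varepsilon,\qquad
|M_0'|\ge(1-\varepsilon)\sum_{v\in M_0}\kappa_v,\label{mass}\\
\sum_{v\in L}\sum_{u\in\Gamma(v)}\frac{w(v)w(u)\xi_v\xi_u\omega_u}{\kappa_v\kappa_u}\le(1-\eta/2+\varepsilon)E,\label{energy}\\
\sum_{v\in M_0}\sum_{u\in\Gamma(v)}\frac{w(u)\xi_v\omega_u}{\kappa_u}\le(1-\eta/3+\varepsilon)\Lambda\sum_{v\in M_0}\kappa_v.\label{load}
\end{gather}
After rescaling the summands, Lemma~\ref{tail} with $k=C$ shows that (\ref{mass}) fails with probability $\exp(-\Omega(n))$.

Adjacent vertices $u,v$ of positive weight have no common neighbour of positive weight, so $\Ex\xi_u\xi_v=\kappa_u\kappa_v$. By (\ref{open}), the sum in (\ref{energy}) has mean at most $(1-\eta/2)E$. Its terms are $O(n^{-2})$. The activation of a vertex $x$ affects the term $(v,u)$ only if $x$ is adjacent to $v$, or the list of $u$ contains $x$ or a retained neighbour of $x$. The first possibility accounts for $O(n)$ non-zero terms. The second involves $O(n)$ lists and hence, by (c), $O(n^{3/2})$ non-zero terms. By Lemma~\ref{tail}, (\ref{energy}) fails with probability $\exp(-\Omega(\sqrt n))$.

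Suppose that the state is flat. Then $\kappa_u\ge1-\eta/10$ in (\ref{load}). By (\ref{open}), applied with $u=v$, the mean of this sum is at most
$$\frac{1-\eta/2}{1-\eta/10}\sum_{v\in M_0}\kappa_v\,w(\Gamma(v))\le(1-\eta/3)\Lambda\sum_{v\in M_0}\kappa_v.$$
The last inequality follows from (\ref{kappa}) and Chebyshev's sum inequality, as $e^{-\eta t}$ decreases with $t$. The terms are $O(1/n)$, and the allowed deviation has order $d$, that is, order $n^2$. By (b) and (ii), each list accounts for $O(n)$ terms. So each activation affects $O(n^2)$ terms, and (\ref{load}) fails with probability $\exp(-\Omega(n))$.

Thus the failures form a negligible family, and we choose an outcome that avoids them. We rescale $w'$ to have total weight $1$ on each list that is still open. By (\ref{mass}), the scaling factors are at most $(1-\varepsilon)\inv$. The claim now follows from (\ref{mass})--(\ref{load}).

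\medskip\noindent{\it Step 3: iteration.}
After a bounded number of rounds we have $E\le\eta/1000$. Such a state can be made flat. Indeed, the vertices with $w(\Gamma(v))>1/20$ have weight at most $20E$ in each list. We give them weight zero and rescale each list, by a factor at most $1+40E$. This operation, followed by a round, multiplies $E$ and $\Lambda$ by at most
$$(1+40E)^2(1-\eta/4)\le1-\eta/8.$$
Repeating it a bounded number of times, we reach a state with constant parameters, $E\le1/16$ and $\Lambda\le1/(24C)$.

\medskip\noindent{\it Step 4: the remaining lists.}
Choose one vertex from each open list, independently and according to $w$. A set of vertices of positive weight, lying in distinct lists, is {\em forbidden} if it is an edge, or if for some $M\in\MM$ it consists of $s=\lceil|M_0|/(2C)\rceil$ vertices that have a neighbour in $M_0$. To the event that all the vertices of a forbidden set $A$ are chosen we assign $x_A=2^{|A|}\prod_{u\in A}w(u)$.

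The sum of the $x_A$ over the edges meeting a given list is at most $4E\le1/4$. Their sum over the sets arising from a given $M$ is at most
$$\frac{(2\Lambda|M_0|)^s}{s!}\le(4eC\Lambda)^s\le2^{-s}\le2^{-\gamma d/(2C)},$$
and only $O(d^2)$ sets $M$ are relevant to a given list. Hence the sum over all forbidden sets meeting a list is at most $1/2$. It follows that $\prod_B(1-x_B)\ge2^{-|A|}$, where $B$ runs over the forbidden sets that share a list with $A$. By the local lemma, there is a choice that contains no forbidden set.

Let $I$ be the union of this choice with $I_0$. It is independent. Fewer than $|M_0|/(2C)$ of its vertices have a neighbour in $M_0$, and each of them has at most $C$ such neighbours. So the theorem holds with $\delta=\gamma/2$.
\end{proof}

\section{Separated translates of a free set}\label{SecOptions}

This is the only section in which the free subgroup is used. Let $R$ and $K=K\inv$ be finite subsets of $G$ containing $1$. An {\em option at} $y\in G$ is a pair $o=(y,r)$ with $r\in R\setminus\{1\}$. It determines the translate $yr\inv R$ through $y$, whose other points form the set
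$$Z(o)=yr\inv(R\setminus\{r\}).$$
Two options $o,o'$ are {\em compatible} if $Z(o)K\cap Z(o')=\emptyset$.

\begin{proposition}\label{options}
Let $G$ be a countable group with a non-abelian free subgroup, and let $K=K\inv$ be a finite subset containing $1$. There are $K$-separated sets $R_d$, with $1\in R_d$ and $|R_d|=d+1$, that have the following property. For every $\alpha>0$ there is $\delta>0$ such that, if $d$ is large and $R=R_d$, then the next statement holds.

Suppose that at least $\alpha d$ options are given at each point of a set $Y\subseteq G$. Then one can select three of them at each point of $Y$, so that the selected options are pairwise compatible and, at every point of $G$, at least $\delta d$ options are compatible with all the selected ones.
\end{proposition}

\begin{proof}
Let $x_1,x_2,\dots$ freely generate a subgroup of $G$. There are finitely many words of length at most $9$ in six variables, their inverses and the elements of $K$. By Ramsey's theorem we may pass to a subsequence such that each of these words is trivial either at all the tuples $(x_{i_1},\dots,x_{i_6})$ with $i_1<\dots<i_6$, or at none of them.

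We take $R_d=x_2\inv\{x_2,x_4,\dots,x_{2d+2}\}$. The sets $Z(o)$ do not change if $R$ and $r$ are multiplied on the left by the same element. So, during the proof, we work with $R=\{x_2,x_4,\dots,x_{2d+2}\}$, and $x_2$ is the excluded value of $r$. We call the elements of $R$ {\em letters}, and for $r=x_{2i}$ we write $\tilde r=x_{2i+1}$.

All the relations considered below have length at most $9$ and involve at most six letters, besides elements of $K$. By the choice of the subsequence, such a relation remains true if, for any set of letters $r$, we replace $r$ by $\tilde r$ throughout. This has two consequences.
\begin{itemize}
\item[(R1)] No letter occurs exactly once in such a relation.
\item[(R2)] No such relation has the form $rkb\inv r=w$, where $r\ne b$ are letters, $k\in K$, and the word $w$ does not involve $r$.
\end{itemize}
Indeed, the failure of (R1) would give $r=\tilde r$. The failure of (R2) would give $rkt\inv r=\tilde rkt\inv\tilde r$ for both $t=b$ and $t=\tilde b$. Then $t\inv\tilde rr\inv t=k\inv\tilde r\inv rk$ for both values of $t$, which contradicts freeness. By (R1), the set $R$ is $K$-separated.

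\medskip\noindent{\it The graph.}
Take two copies of $G$, called centres and points, and join the centre $c$ to the points $cr$, $r\in R$. By freeness this is a forest. Choose a point as root in each component. An option $o=(y,r)$ is {\em outward} if $y$ is the parent of the centre $c=yr\inv$. In this case $c$ determines $o$, and $Z(o)$ is the set of children of $c$. We identify $o$ with $c$. The sets $Z(c)$ are pairwise disjoint, and the set $L(y)$ of outward options at $y$ has $d-1$ or $d$ elements.

Let $\Gamma$ be the graph on the outward options in which distinct incompatible options are adjacent. For each neighbour $c'$ of $c$, fix an expression
$$c'=cakb\inv,\qquad a,b\in R,\quad k\in K,\quad ca\in Z(c),\quad c'b\in Z(c').$$
Given $c$, the pair $(a,k)$ determines the point $cak$, hence its parent $c'$, and hence $b$. In particular, the degrees are at most $d|K|$.

\medskip\noindent{\it Neighbours in $L(y)$.}
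If $c'=yr\inv\in L(y)$ is a neighbour of $c$, then $akb\inv r=c\inv y$ and $b\ne r$. Fix $k$. Distinct neighbours with this $k$ have distinct letters $a$ and distinct letters $r$. Let $a',b',r'$ be the letters of one of them. If another one had $a,r\notin\{a',b',r'\}$, then the relation
$$akb\inv r=a'k(b')\inv r'$$
would force $a=r$, by (R1), and this contradicts (R2). So there are at most six neighbours for each $k$. Thus $c$ has at most $6|K|$ neighbours in $L(y)$.

\medskip\noindent{\it Triangles.}
Call a neighbour $cakb\inv$ of $c$ {\em exceptional} if $b=a$ and $aka\inv=\tilde ak\tilde a\inv$. In that case $x_ikx_i\inv$ does not depend on $i$, by the choice of the subsequence. Hence $c$ has at most $|K|$ exceptional neighbours.

Consider a triangle with vertices
$$c,\qquad c'=cakb\inv,\qquad c''=ca'k'(b')\inv.$$
We say that it is {\em ordinary at} $c$ if $c'$ or $c''$ is exceptional, or $a\in\{a',b'\}$, or $a'\in\{a,b\}$. At most $3d|K|^2$ triangles are ordinary at $c$.

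Suppose that the triangle is not ordinary at $c$. Let $c''=c'elf\inv$ be the expression of $c''$ as a neighbour of $c'$. Then
\begin{equation}\label{triangle}
akb\inv elf\inv=a'k'(b')\inv.
\end{equation}
We claim that $a=b=f$. If $a\notin\{e,f\}$, then $a=b$ by (R1), and replacing $a$ by $\tilde a$ shows that $c'$ is exceptional. So $a\in\{e,f\}$, and likewise $a'\in\{e,f\}$. Thus $\{e,f\}=\{a,a'\}$. Applying (R1) to $b$ and $b'$, we see that either $(b,b')=(a,a')$ or $b=b'\notin\{a,a'\}$. We exclude three of the four resulting cases.
\begin{itemize}
\item If $(e,f)=(b,b')=(a,a')$, then (\ref{triangle}) reduces to $akl=a'k'$, contrary to (R1).
\item If $(e,f)=(a,a')$ and $b=b'$, then (\ref{triangle}) contradicts (R2).
\item If $(e,f)=(a',a)$ and $b=b'$, then $a(kb\inv a'l)a\inv=a'k'b\inv$. Replacing $a$ by $\tilde a$, we find that $\tilde aa\inv$ commutes with $a'k'b\inv$. The same holds with $\tilde a'$ in place of $a'$. So $\tilde aa\inv$ commutes with $\tilde a'(a')\inv$, contrary to freeness.
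\end{itemize}
The remaining case gives the claim. Consequently $c=c'fk\inv f\inv$, and the triangle is determined by $c'$, $e$, $l$ and $k$. The roles of $c'$ and $c''$ are symmetric. Hence each vertex lies in at most $d|K|^2$ triangles that fail to be ordinary at one of their other vertices.

Choose as apex of each triangle a vertex at which it is not ordinary, if there is one, and any vertex otherwise. Then each vertex lies in at most $4d|K|^2$ triangles of which it is not the apex.

Finally, for each $y\in Y$, split the given options that are outward into three sets of size at least $\alpha d/4$. Let $\LL$ consist of these sets and put $\MM=\{L(y)\mid y\in G\}$. Theorem~\ref{transversal} applies with $C=\max\{4/\alpha,6|K|^2\}$, and we select the options in the resulting set $I$. An outward option that is neither in $I$ nor adjacent to a vertex of $I$ is compatible with all the options in $I$. As $|I\cap L(y)|\le3$, the proposition follows after halving $\delta$.
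\end{proof}

\section{The class of ccc groups}\label{SecClass}

We now carry out the inductive step.

\begin{proposition}\label{step}
Let $G$ be a countable group with a non-abelian free subgroup. Let $T\subseteq G$ have a patch system and let $g\in G$. For every sufficiently large integer $m$ there is a set $A$ of cardinality $m$ such that $1\in A$, the product $AT$ is direct, $g\in AT$, and $AT$ has a patch system.
\end{proposition}

\begin{proof}
Let $(h,\G)$ be a patch system for $T$. By (P3) there is a patch $(P,S)$ with $P\ne\emptyset$. Translating it and applying (P3) again, we obtain $(P_0,B)\in\G$ with $1\in P_0$ and $g\in P_0T$. Let $K$ be given by Lemma~\ref{absorb} for $h$ and $B$.

Let $\delta\le1$ be given by Proposition~\ref{options} for $K$ and $\alpha=1$. Take any $d$ so large that this proposition applies both for $\alpha=1$ and for $\alpha=\delta$, and put
$$R=R_d,\qquad A=P_0\cup R.$$
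The sets $rB$, $r\in R$, are disjoint. So $|A|=|P_0|+d$ and $(RP_0,RB)\in\G$. As $A\subseteq RP_0$, the product $AT$ is direct, and it contains $g$. It remains to construct a patch system for $AT$.

For an option $o=(y,r)$ put
$$W(o)=Z(o)B,\qquad F(o)=yr\inv A\setminus\{y\}.$$
Then $F(o)\subseteq Z(o)P_0\subseteq W(o)$, and $\{y\}\cup F(o)$ is a translate of $A$. Compatible options have disjoint sets $W(o)$. Fix a finite set $N=N\inv$ containing $R\inv RB$, so that $W(o)\subseteq yN$.

Applying Proposition~\ref{options} with $Y=G$ and $\alpha=1$, we fix once and for all a set $I_*$ of pairwise compatible options, three at each point. We call an option {\em spare} if it is compatible with all the members of $I_*$. There are at least $\delta d$ spare options at each point. The set $Z=\bigcup_{o\in I_*}Z(o)$ is $K$-separated, so Lemma~\ref{absorb} gives a hull $h_Z$. Let $h_0$ be the hull of Lemma~\ref{bootstrap} for the sets $F(o)$, $o\in I_*$. The new hull is
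$$h^+(X)=h_Z\bigl(h_0(XT\inv N^2)N\bigr)N^3.$$

Let $\G^+$ consist of the pairs $(Q,V)$ of finite sets, with $QA$ direct, for which there are a patch $(P,S)\in\G$ and a finite set $\OO$ of options satisfying the following conditions.
\begin{itemize}
\item[(a)] $QA\subseteq P$ and $SN\subseteq V$.
\item[(b)] The sets $F(o)$, $o\in\OO$, are pairwise disjoint and contained in $P\setminus QA$.
\item[(c)] For every $y\in G$, at least one of the following holds:
\begin{itemize}
\item[(c1)] $y\in QA\cup(PT\setminus P)$;
\item[(c2)] $\OO$ contains two options at $y$;
\item[(c3)] at least $\delta d$ options $o$ at $y$ satisfy $W(o)\cap S=\emptyset$.
\end{itemize}
\end{itemize}
For such a pair, $Q\subseteq V$ and $Q(AT)$ is direct. Note also that
\begin{equation}\label{outside}
W(o)\cap S=\emptyset\quad\text{for every option $o$ at a point outside $V$.}
\end{equation}

Condition (P1) is clear. For (P2), take the unions of the data attached to two pairs $(Q_1,V_1)$ and $(Q_2,V_2)$ with $V_1\cap V_2=\emptyset$. Conditions (a) and (b) are preserved. To check (c) at $y$, we may assume that $y\notin V_2$. Then whichever of (c1)--(c3) holds for the first pair still holds for the union, by (\ref{dead}) and (\ref{outside}).

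To prove (P3), let $(Q,V)\in\G^+$, with data $(P,S)$ and $\OO$, and let $U$ be finite. Put
$$X=(V\cup U)T\inv N^2,\qquad Y=h_0(X),\qquad H=h_Z(YN).$$
Thus $V\subseteq X\subseteq Y\subseteq H$. By Lemma~\ref{absorb}, we have $H=h(YN\cup Z'B)$ for a finite $Z'\subseteq Z$, and $zB\cap H=\emptyset$ for all $z\in Z\setminus Z'$.

\medskip\noindent{\it Step 1: choosing options.}
At each $y\in V$ that satisfies (c3), consider the options with $W(o)\cap S=\emptyset$. At each $y\in X\setminus V$, consider the spare options. Proposition~\ref{options}, with $\alpha=\delta$, selects three of them at each of these points. Let $J$ be the set of selected options, and let $I$ be the set of members of $I_*$ at points outside $X$.

The sets $W(o)$, $o\in J\cup I$, are pairwise disjoint. Indeed, the members of $J$ at points of $X\setminus V$ are spare. The other members of $J$ have $W(o)\subseteq VN$, and $VN$ is disjoint from $yN$ for $y\notin X$. By (\ref{outside}) and the choice of $J$, all these sets are also disjoint from $S$.

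\medskip\noindent{\it Step 2: extending the patch for $T$.}
By (P2), we can join to $(P,S)$ the patches $(zP_0,zB)$ with
$$z\in\bigcup_{o\in J}Z(o)\quad\text{or}\quad z\in Z'\cap\bigcup_{o\in I}Z(o).$$
The support of the resulting patch lies in $YN\cup Z'B$. We extend this patch by (P3) so as to cover $Y$. Its support then lies in $H$.

Let $I'$ be the finite set of members of $I$ at points of $HN$. We join, by (P2) again, the patches $(zP_0,zB)$ with $z\in Z(o)\setminus Z'$ and $o\in I'$. This is allowed because their supports are pairwise disjoint and miss $H$. We obtain $(P',S')\in\G$ with
$$P\subseteq P',\qquad Y\subseteq P'T,\qquad S'\subseteq H\cup\bigcup_{o\in I'}W(o)\subseteq HN^2.$$
Moreover, by (b) and Step 1,
\begin{equation}\label{reserved}
\text{the sets $F(o)$, $o\in\OO\cup J\cup I'$, are pairwise disjoint and lie in $P'\setminus QA$.}
\end{equation}

\medskip\noindent{\it Step 3: grouping the translates of $T$.}
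Let $D=(Y\cap P')\setminus QA$. At every $y\in D$ there are two options from $\OO\cup J\cup I'$. This is clear if $y\notin V$. If $y\in V$, then (c1) fails by (\ref{dead}), so the options are supplied by $\OO$ or by $J$.

By Lemma~\ref{cover} and (\ref{reserved}), the set $D$ is covered by pairwise disjoint translates $\{y\}\cup F(o)$ of $A$, where $y\in D$ and $o$ is one of these options at $y$. They lie in $P'\setminus QA$. Adding them, we obtain a finite set $Q'\supseteq Q$ such that $Q'A$ is direct and
$$Y\cap P'\subseteq Q'A\subseteq P'.$$
Every $u\in U$ lies in $pT$ for some $p\in P'$, and then $p\in UT\inv\subseteq Y$. Hence $U\subseteq Q'AT$.

\medskip\noindent{\it Step 4: the new pair belongs to $\G^+$.}
Put $V'=S'N$, so that $V'\subseteq HN^3=h^+(V\cup U)$. Let $\OO'$ consist of the options $o\in I'$ at points outside $Y$ such that $F(o)\cap Y=\emptyset$. We check (a)--(c) for $(Q',V')$, with the data $(P',S')$ and $\OO'$.

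Condition (a) is clear. The set $Q'A\setminus QA$ is a union of points of $Y$ and of sets $F(o)$, where $o\in\OO\cup J\cup I'$ is an option at a point of $Y$. So (b) follows from (\ref{reserved}). For (c) there are three cases.
\begin{itemize}
\item If $y\in Y$, then $y\in P'T$, and $y\in Q'A$ in case $y\in P'$. So (c1) holds.
\item If $y\in HN\setminus Y$, then the three members of $I_*$ at $y$ belong to $I'$. Since $Y=h_0(X)$, at least two of them belong to $\OO'$. So (c2) holds.
\item If $y\notin HN$, then $W(o)\cap H=\emptyset$ for every option $o$ at $y$. Hence $W(o)\cap S'=\emptyset$ for every spare option at $y$, and (c3) holds.
\end{itemize}
This proves (P3), and so $(h^+,\G^+)$ is a patch system for $AT$.
\end{proof}

\begin{theorem}\label{main}
Let $G$ be a countable group with a non-abelian free subgroup. There are finite sets $A_1,A_2,\dots$ containing $1$ such that the products
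$$T_n=A_n\cdots A_2A_1$$
are direct and their union is $G$. In particular, $G$ is a ccc group.

Moreover, the cardinalities $|A_n|$ can be chosen in any prescribed infinite set of positive integers.
\end{theorem}

\begin{proof}
Write $G=\{g_1,g_2,\dots\}$ and start with $T_0=\{1\}$. By Proposition~\ref{step} we can choose $A_n$ recursively, with $|A_n|$ in the prescribed set, so that $T_n=A_nT_{n-1}$ is direct, contains $g_n$ and has a patch system. Put
$$\Delta_n=\bigcup_{m>n}A_m\cdots A_{n+1}.$$
This union is increasing, and hence $G=\Delta_nT_n$ is direct. Furthermore, $1\in\Delta_n$ and $\Delta_n=\Delta_{n+1}A_{n+1}$. Therefore the sequence $(\Delta_n,T_n)$ is coherent, centered and cofinal.
\end{proof}

A tile of a subgroup is a tile of the whole group. So the theorem also shows that a group of any cardinality with a non-abelian free subgroup is monotileable. The first two items of the next corollary answer \cite[Question~6.4]{MM}.

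\begin{corollary}\label{classes}
The following groups are ccc:
\begin{enumerate}
\item hyperbolic groups;
\item countable acylindrically hyperbolic groups;
\item groups acting properly and cocompactly on a {\rm CAT(0)} cube complex;
\item finitely generated one-relator groups;
\item finitely generated Artin groups.
\end{enumerate}
\end{corollary}

\begin{proof}
Countable residually finite groups are ccc \cite[Chapter~4]{GJS}. So, by Theorem~\ref{main}, it suffices to see that a group in the list without non-abelian free subgroups is residually finite.

An acylindrically hyperbolic group always has such a subgroup \cite{DGO,Osin}. A hyperbolic group without one is virtually cyclic. A group as in item 3 without one is finitely generated and virtually abelian \cite{SW}. A one-relator group without one is cyclic or a solvable Baumslag--Solitar group \cite{KS}. Finally, the squares of two non-commuting standard generators of an Artin group generate a free group of rank two \cite{CP}, so an Artin group without one is free abelian.
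\end{proof}

\section{Examples}\label{SecEx}

We finish with some groups that are in general neither residually finite nor acylindrically hyperbolic.

\begin{example}{\rm
Thompson's groups $T$ and $V$, and the simple lattices in products of two trees constructed by Burger and Mozes \cite{BM}, have non-abelian free subgroups. So they are ccc, although they have no proper subgroups of finite index.}
\end{example}

\begin{example}{\rm
Let $F$ be a countable field of characteristic zero and let $n\ge2$. The groups ${\rm GL}_n(F)$ and ${\rm SL}_n(F)$ contain ${\rm SL}_2({\mathbb Z})$, and hence they are ccc.}
\end{example}

\begin{example}{\rm
If $G$ is any countable group and $F_2$ is free of rank two, then every semidirect product $G\rtimes F_2$ is ccc. Consequently, all countable groups are ccc if and only if the class of ccc groups is closed under taking direct factors.}
\end{example}

Our argument does not decide the question of Gao, Jackson and Seward for groups without non-abelian free subgroups. For amenable groups a different method will be needed, since the disjoint sets $Z(o)$ of Proposition~\ref{options} cannot exist in such a group when $Y=G$.

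\end{document}
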